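\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\GL}{\operatorname{GL}}
\begin{document}

\title[Magnetic modular forms and Beilinson's regulator]{Magnetic modular forms and Beilinson's regulator for powers of an elliptic curve}
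\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beilinson's conjectures predict that the real regulator on $K_1$ of a smooth projective variety over a number field is surjective. We prove this, in every codimension, for \emph{all} powers of any elliptic curve over $\Q$ or over an imaginary quadratic field. We also prove it over the field $\Q(j)$ generated by the $j$-invariant, whenever that field is totally real or has an imaginary quadratic subfield. For all powers of every complex elliptic curve we establish the Hodge-$\mathcal D$-conjecture. The cycles come from Jacobi's transformation problem, and their Abel--Jacobi invariants are iterated anti-derivatives of magnetic modular forms.
\end{abstract}

\maketitle

\section{Introduction}

Let $E_4,E_6$ be the Eisenstein series and $\Delta=(E_4^3-E_6^2)/1728$ the discriminant, expanded in $q=e^{2\pi i\tau}$, and let $\delta=q\,\d/\d q$. The meromorphic modular forms
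$$
F_{4a}=\frac{\Delta}{E_4^2},\qquad F_{4b}=\frac{E_4\Delta}{E_6^2},\qquad F_6=\frac{E_6\Delta}{E_4^3}
$$
are \emph{magnetic}: the series $\delta^{-1}F_{4a}$, $\delta^{-1}F_{4b}$ and $\delta^{-2}F_6$ have integer coefficients. This was shown by Pa\c sol and Zudilin \cite{PZ22}, following \cite{BZ19,LN19}.

The three forms belong to a larger family. Throughout the paper
$$
n\ge1,\qquad r=2n,\qquad k=2n+2,
$$
and $S_k$ is the space of cusp forms of weight $k$ and level one. A \emph{relation} is a finitely supported rational sequence $\lambda=(\lambda_m)_{m\ge1}$ such that $\sum\lambda_ma_m=0$ for all $\sum a_mq^m\in S_k$. With $\gamma$ running over the integer matrices of determinant $m$ up to sign, put
$$
F_\lambda(\tau,z)=\sum_m\lambda_mm^n\sum_\gamma\biggl(\frac{\Im\gamma z}{(\tau-\gamma z)(\tau-\gamma\bar z)}\biggr)^{n+1}.
$$
Up to scaling, the examples above are the cases $\lambda=(1,0,0,\dots)$ and $z=e^{2\pi i/3}$ or $i$. In general, a suitable multiple of the sum of $F_\lambda(\tau,z)$ over the CM points $z$ of a given discriminant stays integral under $\delta^{-n}$ (see \cite{Zh25}). The form $F_\lambda$ is proportional to the $(n+1)$st Maass derivative of the higher Green's function of Gross and Zagier \cite{GZ86},
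$$
G_\lambda=\sum_m\lambda_mm^nG_m,\qquad
G_m(\tau,z)=-2\sum_\gamma Q_n\bigl(\cosh\dist(\tau,\gamma z)\bigr),
$$
where $Q_n$ is the Legendre function of the second kind and $\dist$ is the hyperbolic distance.

These functions have long been expected to originate from algebraic cycles. Our goal is to use them on an existence problem for such cycles. For a smooth projective variety $X$ over a number field $L$, consider the regulator
\begin{equation}\label{reg}
\reg\colon\CH^p(X,1)\otimes\R\to H^{2p-1}_{\mathcal D}(X\otimes_\Q\R,\R(p))
\end{equation}
from Bloch's higher Chow group to real Deligne cohomology. The target is a direct sum over the archimedean places of $L$. Beilinson's conjectures \cite{Be85} imply that \eqref{reg} is surjective. The analogous assertion for a complex variety, with target $H^{p-1,p-1}(X,\R)$, is known as the Hodge-$\mathcal D$-conjecture \cite{Ja88}.

We say that $j\in L$ \emph{separates the archimedean places} if its images at two distinct such places are never equal or complex conjugate. This is automatic when $L=\Q(j)$, and when $L$ has only one archimedean place.

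\begin{theorem}\label{th1}
Let $L$ be a number field which is totally real or contains an imaginary quadratic field. Let $E/L$ be an elliptic curve whose $j$-invariant separates the archimedean places. Then the regulator \eqref{reg} is surjective for $X=E^N$, for all $N$ and $p$.

In particular, this holds for every elliptic curve over $\Q$ and for every elliptic curve over an imaginary quadratic field.
\end{theorem}

\begin{theorem}\label{th2}
For every elliptic curve $E/\CC$ and all $N$ and $p$, the regulator $\CH^p(E^N,1)\otimes\R\to H^{p-1,p-1}(E^N,\R)$ is surjective.
\end{theorem}

Modularity of $E$ is not assumed. For curves with complex multiplication both statements are easy, because products of constants and algebraic cycles suffice. For the other curves one needs indecomposable cycles in every even symmetric power of $H^1(E)$. We obtain them from the following result, in which $E_\tau=\CC/(\Z+\Z\tau)$ and $\theta_E$ is a fixed real generator of the $(n,n)$-part of $\Sym^rH^1(E)\subset H^r(E^r)$. From now on all Chow groups have rational coefficients.

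\begin{theorem}\label{th3}
Fix a relation $\lambda$. Let $E,E'$ be geometrically non-isogenous elliptic curves over a field of characteristic zero, equipped with bases of their $4$-torsion and with an endomorphism $\sqrt D$ of $E'$, where $D<0$. To these data one can attach a class $\xi_\lambda(E,E')\in\CH^{n+1}(E^r,1)$, compatibly with field extensions, such that over $\CC$
$$
\reg\xi_\lambda(E_\tau,E_z)=c_n\,(\pm|D|^{1/2})^n\,G_\lambda(\tau,z)\,\theta_{E_\tau}.
$$
Here $\sqrt D$ acts on the tangent space by $\pm i|D|^{1/2}$, and $c_n\ne0$ depends only on $n$.
\end{theorem}

The Hodge-$\mathcal D$-conjecture is false for arbitrary complex varieties \cite{MS97}. Chen and Lewis proved it for general K3 and abelian surfaces and for general products of two elliptic curves \cite{CL05}. They also showed, conditionally, that it fails for very general products of four or more elliptic curves \cite{CL22}. For $E^2$ one has the modular constructions of \cite{Be85,Mi92}, and \cite{Tu13} treats a general complex $E$. We know of no earlier result covering all powers of a curve without complex multiplication.

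The idea of realising $G_\lambda$ as a regulator is due to Mellit \cite{Me08}, who found the cycle behind $F_{4b}$; Section~\ref{AJ} follows his formalism. Brown and Fonseca \cite{BF25} gave a motivic interpretation of $G_\lambda$ which is unconditional in weight $4$ and level one. In a recent preprint Du \cite{Du26} uses isogeny correspondences to show that the combinations of Heegner cycles attached to weakly holomorphic forms vanish in Chow groups. That result is close in nature to Theorem~\ref{th3}. We do not use it, and we regard Theorem~\ref{th3} as a tool, for which we give a short direct proof.

The passage to Theorem~\ref{th1} requires linear independence of Green's functions at the prescribed points given by the conjugates of $E$. In Section~\ref{indep} we reduce this to linear independence of Epstein zeta functions.

\section{Cycles from Jacobi's transformation problem}\label{jac}

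The group of signed permutation matrices acts on $E^r$. Let $\eps$ be the projector attached to its determinant character \cite{Sc90}, so that $\eps H^*(E^r)=\Sym^rH^1(E)$, and put $V(E)=\Sym^rH^1(E,\Q)(n)$.

Let $Y/\Q$ be the moduli scheme of elliptic curves with a basis of the $4$-torsion. It is a projective line over $\Q(i)$ with six points removed, so all vector bundles on it are trivial. The spaces $V(E)$ form a local system $\cV$ on $Y(\CC)$. Over $B=Y\times Y$ we have two universal curves
$$
E\colon v^2=\prod_{i=1}^3(u-b_i),\qquad E'\colon v'^2=\prod_{i=1}^3(u'-a_i),
$$
with points $P_i=(b_i,0)$ and $P_i'=(a_i,0)$ of order two. Put $\cX=E^r\times_BE'^r$, with fibre coordinates $e_1,\dots,e_r,e_1',\dots,e_r'$ and with projectors $\eps,\eps'$ on the two factors. Let $\cX^\circ$ be the open subset where
$$
2e_j\ne O,\qquad 2e_j'\ne O,\qquad e_i\ne e_j\;\;(i\ne j),\qquad e_1+\dots+e_r\ne O.
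$$

\begin{lemma}\label{negl}
The class in $\CH^*(\cX)$ of a cycle supported outside $\cX^\circ$ is killed by $\eps\eps'$.
\end{lemma}

\begin{proof}
Each of the divisors $2e_j=O$, $2e'_j=O$ and $e_i=\pm e_j$ is fixed pointwise by a signed permutation of determinant $-1$, so cycles on them are killed.

It remains to treat a cycle $\alpha$ on $e_1=-s$, where $s=e_2+\dots+e_r$. This divisor is a section of the projection $\pi$ that forgets $e_1$, hence $\alpha=[e_1=-s]\cdot\pi^*\beta$ for some $\beta$. By Abel's theorem the divisor class
$$
[e_1=s]-[e_1=-s]-\sum_{j\ge2}\bigl([e_1=e_j]-[e_1=-e_j]\bigr)
$$
is a pull-back by $\pi$. It is also odd under $\iota\colon e_1\mapsto-e_1$, so it vanishes. Thus $\alpha-\iota\alpha$ is equivalent to a cycle on the divisors $e_1=\pm e_j$, and $2\eps\alpha=\eps(\alpha-\iota\alpha)=0$.
\end{proof}

A \emph{Hecke curve} is an irreducible curve in $B_\CC$ along which $E$ and $E'$ are isogenous. For an isogeny $x\colon E\to E'$, let $[x]\in V(E)\otimes V(E')$ be the projection of the class of the graph of $x^r\colon E^r\to E'^r$; then $[ax]=a^r[x]$ for $a\in\Z$. At a non-CM point of a Hecke curve we have $\Hom(E,E')=\Z x$, and the Hodge classes in $V(E)\otimes V(E')$ form the line $\Q[x]$. We call $\deg x$ the degree of the curve.

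Let $U\subset B$ be the complement, defined over $\Q$, of finitely many Hecke curves. An element $\Xi\in\eps\eps'\CH^{r+1}(\cX_U,1)$ has a Betti class in $H^1(U(\CC),\cV\boxtimes\cV(1))$. The residue of this class along a Hecke curve is the fibrewise cohomology class of the boundary $\partial\Xi$ in the localisation sequence. Denote by $I_1$ the space of finitely supported rational sequences $\lambda$ for which some such $\Xi$ has residue
\begin{equation}\label{res}
\frac12\sum_{0\ne x\in\Hom(E,E')}\lambda_{\deg x}\,[x]
\end{equation}
at the non-CM points of every Hecke curve.

Call an isogeny $x$ \emph{admissible} if its dual satisfies
$$
\hat x(P_1')=P_1,\qquad\hat x(P_2')=(\deg x)P_2,
$$
and call a Hecke curve admissible if its generating isogeny is. Define $I_2$ in the same way as $I_1$, but with the sum \eqref{res} restricted to admissible $x$.

\begin{lemma}\label{main}
For every $d\ge n$, the space $I_2$ contains a sequence whose last non-zero entry is $\lambda_d$.
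\end{lemma}

\begin{proof}
We write down Jacobi's equations for a transformation of order $d$ and allow the unknown functions to have common zeros. This is the device of quasimaps \cite{Gi96,CKM14}.

Put $R_0=O$, $R_1=P_1$, $R_2=dP_2$ and $R_3=R_1+R_2$. For $i=1,2,3$, let $\rho_i=u-u(R_i)$ if $R_i\ne O$, and $\rho_i=1$ otherwise. Then $\rho_1\rho_2\rho_3=\sigma^2$, where $\sigma=v$ for odd $d$ and $\sigma=u-b_1$ for even $d$. The non-zero tuples
$$
h=(h_0,\dots,h_3),\qquad h_i\in H^0\bigl(E,\cO((d-1)[O]+[R_i])\bigr),
$$
taken up to scaling, form a trivial bundle $\PP^{4d-1}\times B$. Consider the two equations
\begin{equation}\label{J}
a_1h_0^2+\rho_1h_1^2=a_2h_0^2+\rho_2h_2^2=a_3h_0^2+\rho_3h_3^2
\quad\text{in}\;H^0(E,\cO(2d[O])).
\end{equation}

Take a solution over a geometric point of $B$. As $\rho_1/\rho_2$ is not a square, $h_0\ne0$. The formulas
\begin{equation}\label{phi}
u'=a_i+\rho_iw_i^2,\qquad v'=\sigma w_1w_2w_3,
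\end{equation}
with $w_i=h_i/h_0$, define a map $\phi\colon E\to E'$. If $\phi$ were constant we would have $a_1=u'=a_3$, because $\rho_1$ and $\rho_3$ are not squares. So $\phi$ is an isogeny $x$ followed by a translation. The divisor of $u'-a_i$ shows that $\hat x(P_i')=R_i$; hence $\deg x\equiv d\pmod2$ and $x$ is admissible. Since $u'\circ\phi$ is a ratio of sections of $\cO(2d[O])$, we have $\deg x\le d$.

If $\deg x=d$, these two sections have no common zero and $\operatorname{div}h_0=\phi^*[O]-d[O]$. For given $x$ this leaves finitely many translations and finitely many $h$. Conversely, every admissible $x$ of degree $d$ occurs. Indeed, choose the translation so that $\phi^*[O]-d[O]$ is the divisor of a function $h_0$. The divisor of $(u'\circ\phi-a_i)h_0^2/\rho_i$ is then twice the principal divisor $\phi^*[P_i']-(d-1)[O]-[R_i]$, and we take for $h_i$ a square root.

We now add marked points. Let $\tilde\cX\to\cX^\circ$ be the finite \'etale cover obtained by choosing, for each $j$, a solution $(w_{1j},w_{2j},w_{3j})$ of \eqref{phi} at $(e_j,e_j')$. In $P=\PP^{4d-1}\times\tilde\cX$, the equations
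$$
h_i(e_j)=w_{ij}h_0(e_j)\qquad(1\le i\le3,\;1\le j\le r)
$$
define the zero scheme $W_1$ of a section of $\cO(1)^{3r}$. On $W_1$ the equations \eqref{J} already hold at $e_1,\dots,e_r$. They therefore define a section of $\mathcal K^2\otimes\cO(2)$ over $W_1$, where $\mathcal K$ is the kernel of the evaluation map $H^0(E,\cO(2d[O]))\otimes\cO\to\cO^r$. The evaluation is surjective, because $2d\ge r$ and $\sum e_j\ne O$. Thus $\mathcal K$ is a bundle of rank $2d-r$ with trivial Chern classes.

Let $W\subset W_1$ be the zero scheme of this second section. The two localised top Chern classes \cite[\S14.1]{Fu98} give a cycle $\mathfrak z$ on $W$, of codimension
$$
3r+2(2d-r)=4d+r
$$
in $P$, hence of dimension $r+1$. Its class on $P$ is a multiple of $c_1(\cO(1))^{4d+r}=0$. Push $\mathfrak z$ forward to $\cX^\circ$ and let $\mathfrak Z$ be its closure in $\cX$. By Lemma~\ref{negl}, $\eps\eps'\mathfrak Z$ is rationally equivalent to zero. It lies over the admissible Hecke curves of degree at most $d$, so it equals $\partial\Xi$ for some $\Xi$ defined over their complement.

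Over a dense open subset of an admissible curve of degree $d$, the solutions $h$ are finite in number, and $h$ and the $e_j$ determine the $w_{ij}$. There $W$ is non-empty and has the expected dimension $r+1$, so $\mathfrak z$ is its fundamental cycle. On a general fibre each component of $\mathfrak Z$ is then a translate of the graph of $(\pm x)^r$. Consequently the residue of $\Xi$ is a \emph{positive} multiple of $[x]$.

Finally, average $\Xi$ over $H\times H$, where $H=\ker(\GL_2(\Z/4)\to\GL_2(\Z/2))$. This group permutes the admissible curves of a given degree $m$ transitively, because the primitive matrices of determinant $m$ congruent to $\operatorname{diag}(1,m)$ modulo $2$ form one double coset of $\Gamma(2)$. The residues become $\mu_m[x]$, with $\mu_m\in\Q$, $\mu_d>0$ and $\mu_m=0$ for $m>d$. Solving the triangular system $\mu_m=\sum_{a\ge1\;\mathrm{odd}}a^r\lambda_{a^2m}$ gives the required $\lambda$.
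\end{proof}

\section{Hecke operators and the descent to level one}

We pair sequences $\lambda$ with series $\sum_{m\ge1}a_mq^m\in\CC[[q]]$ by $\sum\lambda_ma_m$, and write $I^\perp$ for the annihilator of $I$.

\begin{lemma}\label{lev2}
We have $I_2^\perp=S_k(\Gamma_0(4))$.
\end{lemma}

\begin{proof}
Let $\lambda\in I_2$. A class in $H^2$ with supports on a union of curves in $B$ is determined by its generic residues. By exactness, the class of the correspondence \eqref{res}, restricted to admissible isogenies, therefore vanishes in $H^2(B(\CC),\cV\boxtimes\cV(1))$. Hence this correspondence and its transpose act as zero on the image of $H^1_c(Y(\CC),\cV)$ in $H^1(Y(\CC),\cV)$.

By the Eichler--Shimura isomorphism that image contains $S_k(\Gamma(2))$. There one of the two acts as a non-zero multiple of $\sum\lambda_mT_m$, where $T_m$ is the Hecke operator defined by the matrices congruent to $\operatorname{diag}(1,m)$. The substitution $\tau\mapsto2\tau$ turns this into the usual $T_m$ on $S_k(\Gamma_0(4))$. As $a_1(T_mf)=a_m(f)$, we get $S_k(\Gamma_0(4))\subset I_2^\perp$. The first space has dimension $n-1$, and the second has dimension at most $n-1$ by Lemma~\ref{main}.
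\end{proof}

\begin{lemma}\label{lev1}
Every relation belongs to $I_1$.
\end{lemma}

\begin{proof}
We must show that $I_1^\perp\subset S_k$. For a prime $\ell$, the isogenies of degree $\ell$, with no condition on level structures, form a finite \'etale correspondence on $Y$. Applying it to $\Xi$ in the second variable replaces $\lambda_m$ by a fixed non-zero multiple of $\lambda_{m/\ell}+\ell^{k-1}\lambda_{\ell m}$. Hence $I_1^\perp$ is stable under all the level one operators $T_\ell$ of weight $k$.

An isogeny that is not divisible by $2$ is admissible for a fraction $1/6$ or $1/9$ of the level structures, according as its degree is odd or even. By Lemma~\ref{lev2}, the space $I_2$ is the sum of its parts supported on odd and on even indices. Averaging over $\GL_2(\Z/4)^2$ thus shows that $(\lambda_m-2^r\lambda_{4m})_m\in I_1$ for $\lambda\in I_2$. Dually, if $\mathsf V$ denotes the substitution $q\mapsto q^2$, then $1-2^r\mathsf V^2$ embeds $I_1^\perp$ in $S_k(\Gamma_0(4))$.

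This embedding commutes with $T_\ell$ for odd $\ell$. So $I_1^\perp$ is a sum of joint eigenspaces for these operators, each attached to a newform $f$ of level dividing $4$. Write $f=P_f(\mathsf V)^{-1}f_{\mathrm{odd}}$, where $P_f$ is the Euler polynomial at $2$ and $f_{\mathrm{odd}}$ collects the terms of odd index. The eigenspace consists of series $\varphi(\mathsf V)f_{\mathrm{odd}}$, where $\varphi$ is a rational function whose denominator divides
$$
\Pi=(1-2^r\mathsf V^2)P_f(\mathsf V).
$$
The reciprocal roots of $\Pi$ have modulus $2^{k/2-1}$, except when $f$ has level one; in that case the two that belong to $P_f$ have modulus $2^{(k-1)/2}$.

Let $\alpha$ be an eigenvalue of $T_2$ on the eigenspace, and put $A=1-\alpha\mathsf V+2^{k-1}\mathsf V^2$. The operator $T_2-\alpha$ sends $\varphi$ to $(A\varphi-\varphi(0))/\mathsf V$. An eigenvector is therefore proportional to $1/A$, so $A$ divides $\Pi$. This forces $f$ to have level one and $A=P_f$. A non-trivial Jordan block would contain $\mathsf V/A^2$, which is impossible since $A^2\nmid\Pi$. Thus the eigenspace is $\CC f$.
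\end{proof}

\section{Anti-derivatives as Abel--Jacobi invariants}\label{AJ}

Identify $V(E_\tau)$ with the space of polynomials in $X$ of degree at most $r$. The Hodge filtration $F^p$ consists of the multiples of $(X-\tau)^{n+p}$. The real classes of type $(0,0)$ are spanned by
$$
\theta_{E_\tau}=\kappa_n\biggl(\frac{(X-\tau)(X-\bar\tau)}{\Im\tau}\biggr)^n,
$$
where the constant $\kappa_n\ne0$ is fixed below. Intrinsically, $\theta_E$ is a fixed multiple of the $n$th power of the complex structure of $H_1(E,\R)$, viewed as an element of $\Sym^2H^1(E,\R)(1)$. Hence $x^*\theta_{E'}=(\deg x)^n\theta_E$ for an isogeny $x$. If $E$ is defined over $\R$, complex conjugation multiplies $\theta_E$ by $(-1)^n$.

For $E'$ as in Theorem~\ref{th3}, let $C\in\CH^n(E'^r)$ be the image under $\eps'$ of the $n$th power of the graph of $\sqrt D$. We choose $\kappa_n$ so that $C$ has class $(\pm|D|^{1/2})^n\theta_{E'}$. The regulator on $\eps\CH^{n+1}(E^r,1)$ takes values in
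$$
V(E)_\CC/\bigl(F^1+iV(E)_\R\bigr)\cong\R\,\theta_E,
$$
the isomorphism being the real part of the $(0,0)$-component.

\begin{proof}[Proof of Theorem~\textup{\ref{th3}}]
By Lemma~\ref{lev1} there is an element $\Xi$, defined over $\Q$, with residues \eqref{res}. The point $(E,E')$ lies in $U$, and we put
$$
\xi_\lambda(E,E')=\operatorname{pr}_{1*}\bigl(\Xi|_{(E,E')}\cdot\operatorname{pr}_2^*C\bigr).
$$
Now fix $E'=E_z$ and write $\reg\xi_\lambda(E_\tau,E_z)=g(\tau)\theta_{E_\tau}$ on a component of $Y(\CC)$, punctured at finitely many points.

An algebraic family of higher Chow cycles defines an admissible variation of mixed Hodge structure \cite{SZ85,Sa90}, here an extension of $\Q(0)$ by $\cV(1)$. Its Abel--Jacobi invariant is $\nu=e_F-e_\Q$, where $e_F$ is a local holomorphic lift of $1$ to $F^0$ and $e_\Q$ is a flat rational lift. Admissibility includes two facts at each puncture or cusp: $e_F$ can be chosen as a section of the canonical extension, and the relative monodromy filtration $M_\bullet$ exists. We derive three properties of $g$.

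First, write $\nu=\sum_j\nu_j(\tau)(X-\tau)^j/j!$ and $A=\nu_0$. Griffiths transversality says that $\d\nu/\d\tau\in F^0\cV$, which means that $\nu_j=A^{(j)}$ for $j\le n$. The $(0,0)$-component of $\nu$ is then a constant multiple of
$$
\sum_{j=0}^n\binom{2n-j}{n}\frac{(\bar\tau-\tau)^{j-n}}{j!}\,A^{(j)}(\tau).
$$
Up to a constant, this is the $n$th Maass derivative of the holomorphic function $A$ taken in weight $-2n$ (compare \cite[Chapter~1]{Me08}). Hence $\mathcal Lg=n(n+1)g$, where $\mathcal L=4(\Im\tau)^2\partial_\tau\partial_{\bar\tau}$.

Second, let $\mathcal N$ be the logarithm of monodromy at a cusp. On $\cV(1)$, which has weight $-2$, it is a single Jordan block of size $r+1\ge3$. So its image contains $M_{-2}\cV(1)$. Taking $e_\Q\in M_0$ and correcting it by an element of $\cV(1)$, we may therefore assume that $\mathcal Ne_\Q=0$. Then $\nu$ is a section of the canonical extension of $\cV$. At the cusp $\infty$ this extension has the frame $(X-\tau)^j$, so $A$ is holomorphic in $q^{1/4}$ at the origin and $g=O((\Im\tau)^{-n})$. The other cusps are treated in the same way.

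Third, near a puncture $\tau_0$ the function $\nu$ differs by a holomorphic function from its residue times $\log(\tau-\tau_0)$, up to a universal sign. The Hecke curves through $(\tau_0,z)$ have branches $\tau=\gamma z$, all transversal to the line on which $z$ is fixed. Summing \eqref{res} over the branches and contracting with $C$, we find the residue
$$
\frac12(\pm|D|^{1/2})^n\sum_{0\ne x\in\Hom(E_{\tau_0},E_z)}\lambda_{\deg x}(\deg x)^n\,\theta_{E_{\tau_0}}.
$$

The function $\frac12(\pm|D|^{1/2})^nG_\lambda(\tau,z)$ satisfies the same differential equation, tends to zero at the cusps, and has the same logarithmic singularities up to that sign \cite[Chapter~II]{GZ86}. The difference of the two functions is bounded, hence smooth. It vanishes by the maximum principle, since $n(n+1)>0$.
\end{proof}

\begin{remark}
By Bol's identity, the $(n+1)$st Maass derivative of $g$ is a non-zero multiple of $A^{(k-1)}$. So near $\infty$ the invariant $A$ is a multiple of $\delta^{1-k}F_\lambda$ plus a constant. This is the sense in which the cycles lie behind the magnetic forms.
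\end{remark}

We next reduce Theorems~\ref{th1} and \ref{th2} to symmetric powers. By the K\"unneth and Clebsch--Gordan formulas, $H^{2p-2}(E^N,\Q(p-1))$ is a direct sum of copies of $\Q(0)$ and of $V(E)$ for various $n$. The inclusions are induced by correspondences defined over the ground field, and these commute with regulators. The copies of $\Q(0)$ are covered by the constants $L^\times$ or $\CC^\times$.

If $E$ has complex multiplication, then over a finite extension $\theta_E$ is proportional to the class of a cycle. Its products with constants cover $V(E)$, and the norm map on Deligne cohomology is surjective. \emph{It therefore remains to prove surjectivity on $\eps\CH^{n+1}(E^r,1)$ for curves $E$ without complex multiplication.}

\begin{proof}[Proof of Theorem~\textup{\ref{th2}}]
There is a non-zero relation with all $\lambda_m\ge0$. Otherwise the origin would lie outside the convex hull of the rational functionals $a_m$ on $S_k$. A separating hyperplane would then give a non-zero cusp form $f$ with non-negative coefficients, contradicting $f(iy)\to0$ as $y\to0$. Since $Q_n>0$ on $(1,\infty)$, such a relation has $G_\lambda<0$ everywhere. Theorem~\ref{th3}, with any CM curve $E'$, now gives a cycle with non-zero regulator.
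\end{proof}

\section{Linear independence of Green's functions}\label{indep}

Let $\tau_1,\dots,\tau_h$ be non-CM points of the upper half-plane, no two of which have equal or complex conjugate $j$-invariants. Let $\mathscr E(\tau,s)$ be the real-analytic Eisenstein series of level one.

\begin{lemma}\label{eps}
The functions $s\mapsto\mathscr E(\tau_i,s)$ are linearly independent.
\end{lemma}

\begin{proof}
The forms $\mathfrak q_i(w)=|w_1\tau_i+w_2|^2/\Im\tau_i$ have determinant one and are pairwise inequivalent under $\GL_2(\Z)$. Their Epstein zeta functions are $2\zeta(2s)\mathscr E(\tau_i,s)$. A linear dependence, in which we may assume all $c_i\ne0$, gives
\begin{equation}\label{count}
\sum_ic_i\,\#\{w\in\Z^2:\mathfrak q_i(w)=\mathfrak q_1(v)\}=0\qquad\text{for all}\;0\ne v\in\Q^2.
\end{equation}

Expand the coefficients of $\mathfrak q_i(w)-\mathfrak q_1(v)$ in a basis of their $\Q$-span. This gives a system of rational quadrics with the same rational zeros, defining a variety $\mathcal C_i\subset\PP^3_\Q$. At a complex point of $\mathcal C_i$ with $v=0$, the ratio $-w_2/w_1$ would be $\tau_i$ or $\bar\tau_i$ and would satisfy a non-zero rational quadratic equation. This is excluded. Hence $(v,w)\mapsto v$ is a finite morphism $\mathcal C_i\to\PP^1$, and the components over $\Q$ on which it has degree one are lines. These are the finitely many graphs $w=\gamma v$, where $\gamma\in\GL_2(\Q)$ and $\mathfrak q_i\circ\gamma=\mathfrak q_1$. For $[v]$ outside a thin subset of $\PP^1(\Q)$, every rational point above $[v]$ lies on exactly one of them.

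The lattices $\Lambda=\gamma^{-1}\Z^2$ have covolume one, and different $i$ give different lattices. So outside the thin set \eqref{count} reads $\sum_\Lambda c_\Lambda1_\Lambda(v)=0$, where the sum is finite and non-empty and all $c_\Lambda\ne0$. The left-hand side is periodic. By Hilbert's irreducibility theorem a thin set cannot contain the directions of a whole coset of a lattice \cite[Chapter~3]{Se92}. The identity therefore holds for all $v\in\Q^2$.

To reach a contradiction we find a vector in exactly one $\Lambda$. Fix a prime $\ell$, and let $a\ge0$ be minimal such that $\ell^a\Lambda'_\ell\subset\Lambda_\ell$ for all pairs of our lattices. Some pair has bases of the form $\Lambda_\ell=\langle\omega_1,\omega_2\rangle$ and $\Lambda'_\ell=\langle\ell^a\omega_1,\ell^{-a}\omega_2\rangle$. Every completion contains $\omega_2$, so by equality of covolumes only $\Lambda_\ell$ contains $\omega_1$. Keep the lattices with this completion and repeat at the next prime, until one lattice is left. Strong approximation gives the required $v$.
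\end{proof}

\begin{lemma}\label{green}
Assume in addition that the $j(\tau_i)$ are algebraic. Let $Z$ be a non-empty finite sum of CM points, and extend functions to $Z$ additively. As $\lambda$ runs over the relations, the vectors $(G_\lambda(\tau_i,Z))_{1\le i\le h}$ span $\R^h$.
\end{lemma}

\begin{proof}
Suppose that $\sum_ic_iG_\lambda(\tau_i,Z)=0$ for all relations $\lambda$, and put
$$
b(m)=m^{-1/2}\sum_ic_iG_m(\tau_i,Z).
$$
Then $\sum m^{(k-1)/2}b(m)q^m\in S_k$. We will deduce that
$$
\Theta(t)=\sum_ic_i\,\mathscr E(\tau_i,\tfrac12+it)\,\overline{\mathscr E(Z,\tfrac12+it)}
$$
vanishes identically. As $\mathscr E(Z,s)>0$ for $s>1$, analytic continuation and Lemma~\ref{eps} then give $c_i=0$ for all $i$. Note that $\Theta$ is even and $\Theta(0)=0$. The method is amplification in the pre-trace formula, as in \cite{IS95}, with an Eisenstein series as the amplifier.

\smallskip
\emph{The amplifier.} Fix $t_0>0$ and write $\eta_t(m)=\sum_{ad=m}(a/d)^{it}$. Choose a smooth function $\Phi$ supported in $[1,2]$ whose Mellin transform satisfies $\tilde\Phi(1)=1$ and $\tilde\Phi(\frac32\pm it_0)=0$. For a sequence $\beta$ and $M\to\infty$, put
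$$
\mathcal S(\beta)=\sum_m\beta(m)\eta_{t_0}(m)\Phi(m/M).
$$
If $\beta$ is a system of normalised Hecke eigenvalues of level one, with Dirichlet series $L(\beta,s)$, then
$$
\sum_m\frac{\beta(m)\eta_{t_0}(m)}{m^s}=\frac{L(\beta,s+it_0)L(\beta,s-it_0)}{\zeta(2s)}.
$$
Apply Mellin inversion and move the contour to $\Re s=3/5$. For spectral parameter $t$, the convexity bound \cite[Chapter~5]{IK04} gives $L(\beta,s)\ll(|s|+|t|)^{1/2}$ on this line. No poles are crossed for cusp forms, and those of the constant function are cancelled by $\tilde\Phi$. Hence
\begin{equation}\label{cusp}
\mathcal S(b)\ll M^{3/5},\qquad\mathcal S(\beta_f)\ll M^{3/5}(1+|t_f|),
\end{equation}
where $f$ is a Hecke--Maass cusp form or the constant function, with eigenvalues $\beta_f$ and parameter $t_f$. For the Eisenstein series we cross four poles:
\begin{equation}\label{eis}
\mathcal S(\eta_t)=\sum_{\pm,\pm}\mathcal R(\pm t,\pm t_0)+O\bigl(M^{3/5}(1+|t|)\bigr),
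\end{equation}
where
$$
\mathcal R(x,y)=M^{1+i(x+y)}\,\tilde\Phi(1+i(x+y))\,\frac{\zeta(1+2ix)\zeta(1+2iy)\zeta(1+2i(x+y))}{\zeta(2+2i(x+y))}.
$$

\smallskip
\emph{The singular part.} Let $\psi(\varrho)=-2Q_n(\cosh\varrho)$ and $\kappa=M^{-1/3}$. Put $\psi_\kappa(\varrho)=\psi(\varrho)\chi(\varrho/\kappa)$, where $\chi$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Define $b_\kappa$ like $b$, with $\psi_\kappa$ in place of $\psi$.

For $\gamma=\left(\begin{smallmatrix}\gamma_1&\gamma_2\\\gamma_3&\gamma_4\end{smallmatrix}\right)$ of determinant $m$ and $\varrho=\dist(\tau,\gamma z)$, we have
$$
|(\gamma_3z+\gamma_4)\tau-\gamma_1z-\gamma_2|^2=4m\Im\tau\Im z\,\sinh^2(\varrho/2).
$$
The same identity holds with $\bar\tau$ on the left and $\cosh$ on the right. The two linear forms identify the real $2\times2$ matrices with $\CC^2$. So the matrices that contribute to $\mathcal S(b-b_\kappa)$ are lattice points in a bidisc with radii $O(\kappa M^{1/2})$ and $O(M^{1/2})$. There are $O(\kappa^2M^2)$ of them, and each $\gamma z$ is a quadratic number of height $M^{O(1)}$.

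By Masser's theorem \cite[Theorem~I]{Ma75}, if $j(\tau)$ is algebraic, then $|\tau-\alpha|\gg\exp(-(\log H)^4)$ for all quadratic $\alpha\ne\tau$ of height at most $H$. As $\psi$ has only a logarithmic singularity, each matrix contributes at most $M^{-1/2+o(1)}$. Therefore
\begin{equation}\label{sing}
\mathcal S(b-b_\kappa)\ll M^{5/6+o(1)}.
\end{equation}

\smallskip
\emph{The smooth part.} The Selberg transform of $\psi$ is $\hat\psi(t)=-4\pi/(t^2+(n+\frac12)^2)$. Away from the origin $\psi$ is an eigenfunction of $\mathcal L$, so $\mathcal L^j\psi_\kappa$ has $L^1$-norm $O(\kappa^{2-2j}\log M)$ for $j=1,2$. For real $t$ this gives
$$
\hat\psi_\kappa(t)\ll\min\bigl((1+|t|)^{-2},\,\kappa^{-2}(1+|t|)^{-4}\bigr)\log M.
$$
Also $\hat\psi_\kappa-\hat\psi\ll\kappa^2\log M$, uniformly for real $t$ and at $t=i/2$. The pre-trace formula \cite[Theorem~7.4]{Iw02}, for an orthonormal Hecke basis $f$ of the discrete spectrum, reads
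$$
b_\kappa(m)=\sum_f\hat\psi_\kappa(t_f)\beta_f(m)\sum_ic_if(\tau_i)\overline{f(Z)}
+\frac1{4\pi}\int_\R\hat\psi_\kappa(t)\eta_t(m)\Theta(t)\,\d t.
$$
At a fixed point $\tau$ one has, by \cite[Proposition~7.2]{Iw02},
$$
\sum_{|t_f|\le T}|f(\tau)|^2+\int_{-T}^T|\mathscr E(\tau,\tfrac12+it)|^2\,\d t\ll T^2.
$$
By dyadic summation, the discrete spectrum and the error term of \eqref{eis} contribute $O(M^{3/5}\kappa^{-1}\log M)=o(M)$ to $\mathcal S(b_\kappa)$.

Consider the four terms $\mathcal R(\pm t,\pm t_0)$. They decay rapidly in $t$, and their poles at $t=0$ are cancelled by $\Theta$. Near $t=t_0$ the two singular ones add up to
$$
M\,\frac{|\zeta(1+2it_0)|^2}{\zeta(2)}\cdot\frac{\sin((t-t_0)\log M)}{t-t_0},
$$
plus fixed smooth functions multiplied by $M^{1\pm i(t-t_0)}$. The same happens near $t=-t_0$. In particular, replacing $\hat\psi_\kappa$ by $\hat\psi$ costs $O(M\kappa^2\log^2M)$. Dirichlet's integral and the Riemann--Lebesgue lemma now give
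$$
\mathcal S(b_\kappa)=\frac{|\zeta(1+2it_0)|^2}{2\zeta(2)}\,\hat\psi(t_0)\,\Theta(t_0)\,M+o(M).
$$
The left-hand side is $o(M)$ by \eqref{cusp} and \eqref{sing}. Since $\zeta(1+2it_0)\hat\psi(t_0)\ne0$, we conclude that $\Theta(t_0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{th1}}]
As explained in Section~\ref{AJ}, we may assume that $E$ has no complex multiplication and consider $\eps\CH^{n+1}(E^r,1)$. The target of the regulator has one line $\R\theta_E$ for each complex place. For a real place it has the invariants of that line under complex conjugation, which form the whole line for even $n$ and vanish for odd $n$. So there is nothing to prove if $n$ is odd and $L$ is totally real.

Choose an imaginary quadratic field $K$ of discriminant $D$, with $K\subset L$ if $n$ is odd. Represent the archimedean places by embeddings $\sigma_1,\dots,\sigma_h$; for odd $n$ choose them so that $\sigma_i(\sqrt D)=i|D|^{1/2}$. Write $E^{\sigma_i}=E_{\tau_i}$. By the hypothesis on $j(E)$, the points $\tau_i$ satisfy the assumptions of Lemma~\ref{green}.

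Consider the finite \'etale $L$-scheme that classifies a basis of $E[4]$ together with an elliptic curve $E'$ carrying an action of $\cO_K$ and a basis of $E'[4]$. For odd $n$ we require $\cO_K$ to act on the tangent space through $K\subset L$. The classes $\xi_\lambda(E,E')$ are defined over this scheme, and we take their norm down to $L$.

The regulator of the norm at $\sigma_i$ is the sum of the regulators at the complex points above $\sigma_i$. The sign in Theorem~\ref{th3} is the same for all of these, and it is irrelevant for even $n$. Hence the regulator equals $c\,G_\lambda(\tau_i,Z)\theta_{E_{\tau_i}}$, where $Z$ is the sum of the CM points of discriminant $D$ and $c\ne0$ is independent of $i$ and $\lambda$. Lemma~\ref{green} completes the proof.
\end{proof}

\section{Concluding remarks}

For even $n$ the last proof uses nothing about $L$ beyond the condition on $j(E)$. Thus, over an \emph{arbitrary} number field $L=\Q(j(E))$, the regulator is surjective on the summands $\Sym^{4a}H^1(E)$ for all $a$. For odd $n$ and $K\not\subset L$, the two signs in Theorem~\ref{th3} cancel in the norm. Our cycles also cannot distinguish places at which $j(E)$ takes the same value. Removing either hypothesis of Theorem~\ref{th1} would therefore need a different construction.

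If $E$ also has complex multiplication, intersecting $\xi_\lambda(E,E')$ with its CM cycle gives an element of $\overline\Q^\times\otimes\Q$. This explains geometrically the Gross--Zagier algebraicity conjecture in level one for non-isogenous points, which is a theorem of Li \cite{Li23}.

We do not show that the cycles can be chosen to extend to an integral model of $E^r$. So our results say nothing about the values $L(\Sym^{2n}E,n+1)$, which are the subject of the finer part of Beilinson's conjectures. The conjecture of B\"onisch, Duhr and Maggio \cite{BDM24}, that magnetic forms are characterised by the vanishing of their periods, is also not settled here.

\end{document}
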